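\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{teo}{Theorem}[section]
\newtheorem{pro}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\Sp}{{\mathbb S}^{2}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\An}{{\mathbb A}}

\begin{document}

\title[Nilpotent groups of surface homeomorphisms]
{Fixed points and finite orbits of nilpotent groups of surface homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{MSC-class. Primary: 37C85, 37E30; Secondary: 37C25, 55M20, 57K20}

\maketitle

\section*{Abstract}
Every locally nilpotent group of homeomorphisms of a compact surface $S$ with $\chi(S)\neq0$ has a finite orbit. No differentiability is needed. If $S$ is closed and oriented, $\chi(S)<0$ and the group preserves orientation, some orbit has at most $\max(|\chi(S)|,4)$ points, and this bound is optimal in every genus.

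If $\chi(S)<0$ and all elements are isotopic to the identity, there is a global contractible fixed point. We also show that commuting orientation-preserving homeomorphisms of the closed disc have a common fixed point.

\section{Introduction}
Let $S$ be a compact connected surface with $\chi(S)\neq0$. By the Lefschetz formula, each homeomorphism of $S$ has a periodic point. If $S$ is closed and oriented, $\chi(S)<0$ and orientation is preserved, the period can be taken at most $|\chi(S)|$. This bound is sharp, and is due to Nielsen \cite{Ni} and, in genus two, to Dicks and Llibre \cite{DL}.

Lima \cite{Li} and Plante \cite{Pl} found global fixed points for continuous actions of connected abelian and nilpotent Lie groups. For discrete groups the theory has relied on differentiability. Bonatti \cite{Bo1,Bo2} treated commuting diffeomorphisms $C^1$-close to the identity. Druck, Fang and Firmo \cite{DFF} did the same for nilpotent groups on $\Sp$, and asked whether their results hold for homeomorphisms. Handel \cite{Ha} studied commuting pairs on $\Sp$, assuming smoothness or finiteness of fixed point sets. Franks, Handel and Parwani settled the case of abelian groups of $C^1$-diffeomorphisms \cite{FHP1,FHP2}. The nilpotent $C^1$ case was solved in \cite{R1,FLR} for the sphere and the plane, and by Rib\'on \cite{R2} for $\chi(S)<0$. He also bounded the size of the orbit by a function of $\chi(S)$, which is not made explicit and is not sharp.

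We remove the differentiability hypothesis from both main theorems of \cite{R2} and find the optimal bound. We write $\Homeo_0(S)$ for the group of homeomorphisms isotopic to the identity. If $\chi(S)<0$, each of them has a unique \emph{identity lift} to the universal cover, commuting with the deck transformations. For $G<\Homeo_0(S)$, the set $\Fix_c(G)$ of global \emph{contractible} fixed points is the projection of the common fixed point set of these lifts.

\begin{thmx}\label{A}
Let $S$ be a compact connected surface with $\chi(S)\ne0$ and let $G<\Homeo(S)$ be locally nilpotent. Then $G$ has an orbit $\mathcal O$ with $\sharp\mathcal O\le\max(2|\chi(S)|,8)$, which lies in $\Fix_c(G\cap\Homeo_0(S))$ if $\chi(S)<0$.

If moreover $S$ is closed and oriented, $\chi(S)<0$ and $G$ preserves orientation, we can take
\[ \sharp\mathcal O\le\max(|\chi(S)|,4). \]
This bound is attained on every such surface.
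\end{thmx}

\begin{thmx}\label{B}
Let $S$ be a compact connected surface with $\chi(S)<0$. Every locally nilpotent subgroup of $\Homeo_0(S)$ has a global contractible fixed point.
\end{thmx}

Both results depend on the following one, which was known for $C^1$-diffeomorphisms \cite{FHP1,R1,FLR}.

\begin{thmx}\label{C}
A finitely generated nilpotent group of orientation-preserving homeomorphisms of $\R^2$ with a bounded orbit has a global fixed point.
\end{thmx}

By radial extension and compactness, every locally nilpotent group of orientation-preserving homeomorphisms of the closed disc has a global fixed point. To our knowledge this is new even for two commuting homeomorphisms. We do not claim that the first bound in Theorem~\ref{A} is optimal. Unlike \cite{FLR}, we keep finite generation in Theorem~\ref{C}.

\section{Outlook of the paper}
In \cite{FHP1,FHP2,R1,R2}, differentiability ensures that a map is isotopically trivial near the accumulation points of its fixed point set. This gives a Thurston decomposition. A homeomorphism may instead braid its fixed points at every scale. In section~\ref{s:red} we show that reducing curves still exist if a commuting map acts on those points with finitely many minimal sets.

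In section~\ref{s:plane} these curves allow us to lift an action on the plane to the universal cover of the complement of finitely many minimal sets, while keeping a bounded orbit. A compactness argument then gives Theorem~\ref{C}.

Sections~\ref{s:ann} and~\ref{s:B} deal with Theorem~\ref{B}. If it fails, we find two minimal sets in an annulus, each lying above the other, which is absurd. Theorem~\ref{A} is reduced in section~\ref{s:A} to a count for periodic and pseudo-Anosov maps.

Several tools come from earlier work. The use of fixed points linked with a compact set and of compactly covered classes comes from \cite{Ga,FHP1,FLR}. The use of many generic elements comes from \cite{FHP2}. The isotopic triviality of the derived group and the division into cases in section~\ref{s:A} follow \cite{R2}. Our way of adding fixed points one by one is inspired by maximal isotopies \cite{Ja,BCL}.

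\section{Preliminaries}
Unless stated otherwise, surfaces are oriented and homeomorphisms preserve orientation. A homeomorphism is \emph{trivial rel $X$} if it is isotopic to the identity relative to $X$, and a group is trivial rel $X$ if all its elements are. Minimal sets are compact.

\subsection{Nilpotent groups}
Let $G$ be a finitely generated nilpotent group. Its subgroups are finitely generated and subnormal, and its non-trivial normal subgroups meet the center. For $c$ in the derived group $G'$, the word length of $c^n$ is $o(n)$. Finally, $G$ is a quotient of a group having a central series with infinite cyclic factors. The number of infinite factors in a cyclic series is the \emph{Hirsch length}. Actions need not be faithful.

\subsection{Nielsen classes}
Let a finitely generated group $H$ act on a surface $\Sigma$, preserving a closed set $X$. Given $z\in\Fix(H)\setminus X$, let $M$ be its component in $\Sigma\setminus X$. Let $\tilde H$ be the lift of the action to the universal cover $\tilde M$ that fixes a chosen lift of $z$. The \emph{class of $z$ rel $X$} is the projection of $\Fix(\tilde H)$. Its \emph{fixed subgroup} is the centralizer of $\tilde H$ in the deck group, that is, the subgroup of $\pi_1(M,z)$ fixed by $H$.

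A class is \emph{compactly covered} if $\Fix(\tilde H)$ is compact, or equivalently if it is compact with trivial fixed subgroup. It is \emph{peripheral} to a puncture if its fixed subgroup contains a loop freely homotopic to a small circle around the puncture. Classes are open in $\Fix(H)\setminus X$, and fixed points close to a fixed puncture are peripheral to it.

For a single homeomorphism, a class corresponds to a conjugacy class of lifts and can be followed along an isotopy. Its index is constant if it stays in a compact subset of $M$. It is \emph{essential} if its index is non-zero. We use the following standard facts.

\begin{itemize}
\item[(N1)] Suppose that $\Sigma$ is closed and the points of $X\cap\Fix(f)$ are isolated in $X$. Then the non-peripheral classes of $f$ rel $X$ are compact and finite in number, and their indices are invariant under isotopy rel $X$.
\item[(N2)] Suppose that $f$ and $g$ commute up to isotopy rel $X$, and that $g$ preserves the conjugacy class of lifts of $f$ defined by $y\in\Fix(f)\setminus X$. Then $g$ can be isotoped rel $X$ so that it fixes $y$ and commutes with $f$ up to isotopy rel $X\cup\{y\}$.
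\item[(N3)] For a homeomorphism of a compact surface of negative Euler characteristic, a class with non-trivial fixed subgroup has index at most $0$ \cite{JG,JWZ}.
\end{itemize}
For (N2), choose a lift of $g$ that commutes, on the fundamental group, with the lift of $f$ fixing $\tilde y$. Isotope it to fix $\tilde y$ and use the Birman exact sequence.

\subsection{Isotopies}
\begin{teo}[{\cite[Theorem 1]{BCL}}]\label{t:bcl}
A homeomorphism that is trivial rel every finite subset of a closed set $X$ is trivial rel $X$.
\end{teo}

The next lemma says that isotopy classes relative to finitely many fixed points are locally constant.

\begin{lem}\label{l:loc}
Let $H$ be finitely generated, let $A\subset\Fix(H)$ be finite, and let $L$ be a closed invariant set disjoint from $A$. Let $\theta$ be supported in sufficiently small discs $D_a$ around the points $a\in A$, with $\theta^{-1}(A)\subset\Fix(H)$. Then $\theta h\theta^{-1}$ is isotopic to $h$ rel $A\cup L$ for all $h\in H$.
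\end{lem}
\begin{proof}
For a generator $h$, the map $\theta h\theta^{-1}h^{-1}$ fixes $A$ and is supported in $\bigcup(D_a\cup h(D_a))$. This set lies in a union of disjoint discs missing $L$, one for each $a$. Apply Alexander's trick.
\end{proof}

A nilpotent subgroup of the mapping class group of a finite type hyperbolic surface has a canonical invariant multicurve. We call its complementary components \emph{pieces}. The stabilizer of a piece $W$ induces on $W$ a group that is finite or is virtually generated by a pseudo-Anosov class \cite{BLM,Iv}. This group is realized isomorphically by a group $\Theta$ of periodic and pseudo-Anosov homeomorphisms, its \emph{model} (see \cite{Ke} and \cite[Lemma 2.1]{R1}). An interior fixed point of a non-trivial element of $\Theta$ is by itself an essential class with trivial fixed subgroup \cite{JG}.

\begin{lem}\label{l:transfer}
Let $G$ act on a closed surface $\Sigma$, preserving a closed totally disconnected set $X$, and put $M=\Sigma\setminus X$. Let $W\subset M$ be a connected incompressible subsurface with compact boundary and non-abelian fundamental group, invariant up to isotopy. Suppose that the outer action on $\pi_1(W)$ lifts to a homomorphism $\alpha:G\to\mathrm{Aut}(\pi_1(W))$. Then $\alpha$ is induced by a lift of $G$ to $\tilde M$.

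If $\alpha(g)$ has trivial fixed subgroup, so does $\tilde g$. If in addition $\alpha(g)$ defines an essential class in $W$ and the points of $X\cap\Fix(g)$ are isolated in $X$, then $\Fix(\tilde g)$ is compact and non-empty.
\end{lem}
\begin{proof}
Each element has a lift that preserves a chosen lift $\tilde W$ and induces $\alpha$. It is unique because $\pi_1(W)$ has trivial centralizer. If $\alpha(g)$ has trivial fixed subgroup, $\tilde g$ preserves no boundary line of $\tilde W$. So it fixes just one vertex of the tree dual to the lifts of $\partial W$, and its centralizer lies in $\pi_1(W)$ and is trivial. After an isotopy making $W$ invariant, all fixed points of $\tilde g$ lie in $\tilde W$. Now use (N1).
\end{proof}

\subsection{Fixed points linked with a compact set}\label{ss:cycles}
Let $\Sigma$ be the plane or the open annulus. Let $v$ be a homeomorphism of $\Sigma$ with a lift $\tilde v$ that commutes with the deck group, and let $Z$ be the projection of $\Fix(\tilde v)$. Let $C$ be a non-empty compact invariant set disjoint from $Z$. The set $B$ of points of $Z$ that are not peripheral rel $C$ to an end of $\Sigma$ is compact.

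An \emph{$\epsilon$-cycle} is a periodic sequence $(y_i)$ in $C$ with $d(v(y_i),y_{i+1})<\epsilon$. After moving their points slightly, finitely many $\epsilon$-cycles become a union $O$ of periodic orbits of a homeomorphism $v'$. As $\epsilon\to0$, we can take $v'$ uniformly close to $v$ and equal to $v$ outside an arbitrarily small neighborhood of $C$. In particular $Z$ is unchanged.

\begin{lem}\label{l:index}
For small $\epsilon$ and any non-empty finite family of $\epsilon$-cycles, let $B'$ be the set of points of $Z$ that are not peripheral to an end of $\Sigma$ for $v'$ rel $O$. Then $B'$ is a union of classes of $v$ rel $C$, it is contained in $B$, and its index is at least $\chi(\Sigma)$.

In particular, if $\Sigma$ is the plane, $v$ has an essential class rel $C$ that is not peripheral to $\infty$.
\end{lem}
\begin{proof}
Points of $Z$ near the ends are peripheral in both senses. The rest of $Z$ is compact. There, equivalence and peripherality rel $C$ are witnessed by local homotopies and finitely many compact ones. For small $\epsilon$ these are not affected by the perturbation. This proves the first two assertions.

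Isotope $v'$ rel $O$ so that it extends to the compactification of $\Sigma\setminus O$ by circles. The index of $B'$ is preserved by (N1). The classes that come from $\tilde v$ miss the circles at $O$ and have total index $\chi(\Sigma)$. The peripheral ones have non-positive index by (N3).
\end{proof}

\begin{defi}
Let a finitely generated group $H$ act on $\Sp$, and let $L$ be a compact invariant set disjoint from $\Fix(H)$. Let $Y\subset\Fix(H)$ be finite with $\sharp Y\ge2$. A point $z\in\Fix(H)\setminus Y$ is \emph{detached} from $Y$ if $H$ acts trivially on $\pi_1(\Sp\setminus Y,z)$, and the fixed subgroup of $z$ rel $Y\cup L$ has trivial image in that group.
\end{defi}

\begin{lem}\label{l:det}
\begin{enumerate}
\item Let $\tilde H$ be a lift to the universal cover of $\Sp\setminus Y$ that commutes with the deck group and preserves a non-empty compact set $C$ over $L$. If $\tilde z\in\Fix(\tilde H)$ is not peripheral to $\infty$ rel $C$, its projection is detached from $Y$.
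\item For each $\eta>0$ there is $\delta>0$ such that $d(z,Y)\ge\delta$ whenever $\mathrm{diam}\,Y\ge\eta$ and $z$ is detached from $Y$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) A fixed loop with image $T\ne1$ would place all the points $T^k\tilde z$ in the class of $\tilde z$ rel $C$. But this class is bounded.

(2) If $d(z,Y)$ is small, there is a small loop $\sigma$ at $z$ around a point of $Y$. This loop and its images under the generators of $H$ lie in a disc $D$ that misses $L$ and does not contain all of $Y$. They are homotopic in $\Sp\setminus Y$, hence in the incompressible subsurface $D\setminus Y$. So $\sigma$ is fixed rel $Y\cup L$, a contradiction.
\end{proof}

\section{Reducing curves}\label{s:red}
In this section $E\subset\Sp$ is an infinite closed totally disconnected set, and it is a finite union of minimal sets of a homeomorphism $g$. A \emph{curve} is an isotopy class of simple closed curves in $\Sp\setminus E$ with at least two points of $E$ on each side. A \emph{multicurve} is a non-empty finite family of disjoint curves.

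\begin{teo}\label{t:key}
Let $f$ fix $E$ pointwise and commute with $g$ up to isotopy rel $E$. If $f$ is not trivial rel $E$, there is an $f$-invariant curve that crosses no $f$-invariant curve.
\end{teo}

\begin{cor}\label{c:key}
Let $G=\langle H,g\rangle$ be nilpotent, where $H$ is normal and fixes $E$ pointwise. Then $H$ is trivial rel $E$ or $G$ preserves a multicurve.
\end{cor}
\begin{proof}
If $H$ is not trivial rel $E$, choose $f\in H$ whose class rel $E$ is non-trivial and central in the image of $G$. The curves given by Theorem~\ref{t:key} are pairwise disjoint and permuted by $G$. Take an invariant probability measure with support $E$. Along an orbit of such curves, the sides of smaller measure have equal positive measure and are disjoint. So the orbit is finite.
\end{proof}

\subsection{Finite subsets}
For a finite set $A\subset\Fix(f)$, let $[f]_A$ be the class of $f$ in the pure mapping class group of $(\Sp,A)$. This group is torsion-free, and $[f]_A$ is the identity or pseudo-Anosov on each of its pieces. The \emph{holes} of a piece $P$ are the components of $\Sp\setminus P$, punctures included. A pure class commuting with $[f]_A$ preserves every piece.

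Call $A$ a \emph{pseudo-Anosov set} if $[f]_A$ is pseudo-Anosov. In that case a class commuting with $[f]_A$ has a positive power in $\langle[f]_A\rangle$. If $B\subset A$ is a pseudo-Anosov set, all reducing curves of $[f]_A$ are inessential rel $B$. So there is a piece $P_A$ having the points of $B$ in distinct holes, and any three points of $B$ determine it. This piece is pseudo-Anosov. Choosing one point of $A$ in each hole of a pseudo-Anosov piece gives a pseudo-Anosov set.

A tuple is \emph{recurrent} if it belongs to a minimal set of $g\times\dots\times g$. Its return times to any neighborhood have bounded gaps, and it is recurrent for all powers of $g$. Recurrent tuples are dense in $E^k$. Indeed, they are preserved by the coordinatewise action of $\Z^k$, which is minimal on each product of minimal sets.

Let $w$ commute with $f$ up to isotopy rel a $w$-invariant set of fixed points of $f$ containing $A$. Call $w$ a \emph{close return} of $A$ if it keeps each point of $A$ in its disc from Lemma~\ref{l:loc}. Choose $\theta$ supported in these discs such that $\theta w$ fixes $A$. By that lemma, $w_A:=[\theta w]_A$ commutes with $[f]_A$.

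\begin{pro}\label{p:max}
Under the hypotheses of Theorem~\ref{t:key}, if $E$ contains a pseudo-Anosov set then it contains a maximal one.
\end{pro}
\begin{proof}
By Lemma~\ref{l:loc} there is a recurrent pseudo-Anosov set $B$. We bound the cardinality of the pseudo-Anosov sets $A$ with $B\subset A\subset E$.

\emph{Step 1: marking periodic points of $f$.} Let $\phi$ be the pseudo-Anosov representative of $[f]_B$. Let $Y^*=\{y_1^*,\dots,y_k^*\}$ be a union of two periodic orbits of $\phi$ with different periods, both greater than $1$. Let $n$ be a common period and put $f_1=f^n$. A rotation has no such pair of orbits, so $[\phi^n]_{Y^*}\neq1$.

We construct $Y_0=\{y_1,\dots,y_k\}\subset\Fix(f_1)\setminus E$ and a homeomorphism $g_1$ such that:
\begin{itemize}
\item $[f_1]_{B\cup Y_0}$ is conjugate to $[\phi^n]_{B\cup Y^*}$ by a map that is trivial rel $B$;
\item $g_1$ is isotopic rel $E$ to a positive power of $g$, fixes $Y_0$ pointwise, and commutes with $f_1$ up to isotopy rel $E\cup Y_0$.
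\end{itemize}
Suppose this is done for $Y=\{y_1,\dots,y_{i-1}\}$. The point $y_i^*$ defines an essential non-peripheral class $C$ of $f_1$ rel $B\cup Y$. It contains no fixed point of $f$. Otherwise the lift of $\phi^n$ rel $B$ defined by $y_i^*$ would be the $n$-th power of a lift of $\phi$. As it has just one fixed point, $\phi$ would fix $y_i^*$. Thus $C$ is compact and misses $E$, so it contains an essential class $N$ rel $E\cup Y$.

Let $w=g_1^j$. Follow $w(C)$ along an isotopy rel $E\cup Y$ from $wf_1w^{-1}$ to $f_1$. It remains non-peripheral rel $w(B)\cup Y$. It also remains disjoint from $E$, as the isotopy is constant there. Hence it stays in a compact subset of $\Sp\setminus(E\cup Y)$, and $w(N)$ continues to an essential class $w_*N$ of $f_1$.

There is a neighborhood $U$ of $E\cup Y$ with the following property. For all $B'\subset E$ close enough to $B$, each fixed point of $f_1$ in $U\setminus(E\cup Y)$ is, rel $B'\cup Y$, peripheral or equivalent to a point of $E$. So $w_*N$ misses $U$ for infinitely many $j$. Only finitely many classes meet the complement of $U$. Hence a positive power of $g_1$ preserves $N$. Take $y_i\in N$ and apply (N2).

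\emph{Step 2: an element that is trivial rel $Y_0$.} The set $B\cup Y_0$ is pseudo-Anosov for $f_1$. For a close return $w=g_1^j$ with $j>0$, we get $w_{B\cup Y_0}^a=[f_1]_{B\cup Y_0}^b$ with $a>0$. So $u=g_1^{ja}f_1^{-b}$ is trivial rel $Y_0$, and it acts on $E$ as a positive power of $g$. Let $E_\infty$ be the union of the infinite minimal sets in $E$. Passing to a power, assume that $u$ fixes the finitely many other points of $E$. They are isolated in $E$.

\emph{Step 3: marking fixed points of $u$.} Consider finite sets $Y\supset Y_0$ and maps $f_2$ with the following properties. The map $u$ is trivial rel $Y$. The map $f_2$ fixes $E\cup Y$ pointwise, is isotopic rel $E\cup Y_0$ to a positive power of $f_1$, and commutes with $u$ up to isotopy rel $E\cup Y$. We claim that they can be chosen so that
\begin{equation}\label{e:unb}
\text{no orbit of $\tilde u$ over $E_\infty$ is bounded,}
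\end{equation}
where $\tilde u$ is the identity lift to the universal cover of $\Sp\setminus Y$.

Start with $Y_0$ and $f_1$. If \eqref{e:unb} fails, $\tilde u$ has a compact invariant set over $E_\infty$. Lemma~\ref{l:index} gives an essential class $\tilde N$ relative to this set that is not peripheral to $\infty$. If its projection meets $E$, add a point of the intersection to $Y$.

Otherwise $\tilde N$ contains an essential class relative to the preimage of $E$. Being compact, that class has trivial stabilizer in the deck group. So it projects homeomorphically to an essential class $N$ of $u$ rel $E\cup Y$, which is not peripheral to a point of $Y$. Nor is $N$ peripheral to a point of $E\setminus Y$, since $\tilde N$ would contain a lift of that point. By (N1), a power of $f_2$ preserves $N$. Use (N2) to add a point of $N$ to $Y$, changing $f_2$ but not $u$.

In both cases the new point is contractible, so $u$ is still trivial rel the enlarged set. By Lemma~\ref{l:det} with $L=E_\infty$, the new point is at distance at least $\delta$ from the previous ones, where $\delta$ does not depend on the stage. So the process stops.

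\emph{Step 4: the bound.} Let $A\supset B$ be a pseudo-Anosov subset of $E$. Move it slightly to make it recurrent. Then $B$ becomes a set $B'$, and both $A$ and $B'\cup Y_0$ are pseudo-Anosov sets for $f_2$. They determine the same piece $P$ of $[f_2]_{A\cup Y}$.

Let $w=u^j$ be a close return of $A\cup Y$. Choose $Z$ with $Y_0\subset Z\subset A\cup Y$ and one point in each hole of $P$. Then $w_Z^a=[f_2]_Z^b$ for some $a>0$ and $b$. Since $w$ is trivial rel $Y_0$ and $[f_2]_{Y_0}\ne1$, we have $b=0$. Hence $w_{A\cup Y}$ is the identity on $P$.

Suppose that some $x\in A\cap E_\infty$ lies in a hole $D$ that misses $Y$. Then $w_{Y\cup\{x\}}$ has a representative equal to the identity on $P\cup D$. It acts on $\pi_1(\Sp\setminus Y,x)$ by an inner automorphism that fixes the non-abelian image of $\pi_1(P\cup D)$. So it acts trivially. This means that $\tilde u^j(\tilde x)$ is close to $\tilde x$, for a lift $\tilde x$ of $x$. The times $j$ have bounded gaps, so the orbit of $\tilde x$ is bounded, contrary to \eqref{e:unb}.

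The points of $A$ lie in distinct holes. Therefore $\sharp A\le\sharp Y+\sharp(E\setminus E_\infty)$.
\end{proof}

\subsection{Proof of Theorem \ref{t:key}}
We first find a simple closed curve $\beta\subset\Sp\setminus E$, an integer $m$, and distinguished canonical reducing curves of the classes $[f]_A$, with these properties:
\begin{itemize}
\item[(a)] all large finite $A\subset E$ have distinguished curves, and for $A\subset A'$ each one for $A$ is the image of one for $A'$;
\item[(b)] if a compact connected subsurface $S_0\subset\Sp\setminus E$ contains $\beta\cup f^m(\beta)$, every distinguished curve for $A$ is isotopic rel $A$ into $S_0$.
\end{itemize}

Suppose that there is a pseudo-Anosov set, and take a maximal one $B$. For $A\supset B$, every hole of $P_A$ contains exactly one point of $B$. So the class induced on $P_A$ is $[f]_B$. Distinguish the boundary curves of $P_A$. For $A'\supset A$, the curves of $\partial P_{A'}$ are invariant rel $A$, so they do not cut $P_A$. Hence each hole of $P_{A'}$ is isotopic rel $A$ into the corresponding hole of $P_A$. Both families of holes partition $A$, and (a) follows.

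Take $\beta$ essential rel $B$. By \cite{MM}, some power $[f]_B^m$ moves every vertex of the arc and curve graph a distance greater than $2$. So no essential arc or curve in $P_A$ is disjoint from the projections of both $\beta$ and $f^m(\beta)$. Hence $\partial S_0$ does not cut $P_A$. As $\beta$ does, we get (b).

If there is no pseudo-Anosov set, every $[f]_A$ is a multitwist. By Theorem~\ref{t:bcl}, some $[f]_B$ has a twist curve $c_B$. Distinguish the twist curves that become $c_B$ rel $B$. Then (a) holds. Let $\beta$ cross $c_B$ essentially and put $m=3$. For a multitwist $\tau$ with exponents $n_j$ along curves $c_j$, we have \cite[Lemma 4.2]{Iv}
\[ i(\tau(\beta),\beta')\ge\sum_j(|n_j|-2)\,i(\beta,c_j)\,i(c_j,\beta')-i(\beta,\beta'). \]
Taking $\tau=[f^3]_A$ and $\beta'\subset\partial S_0$ shows that no distinguished curve crosses $\partial S_0$. This gives (b).

Fix $S_0$ as in (b), with every complementary disc meeting $E$. For large $A$, curves of $S_0$ that are isotopic rel $A$ are isotopic in $S_0$. By (a) and (b), a single curve $c\subset S_0$ is a canonical reducing curve of $[f]_{A'}$ for all large $A'$. Thus, rel $A'$, it is invariant and crosses no invariant curve \cite{BLM}. Isotopy and intersection number of two given curves rel $E$ are detected by all large finite subsets. So the same holds rel $E$. \qed

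\section{Proof of Theorem \ref{C}}\label{s:plane}
\subsection{Lifting the action}
Here $G=\langle H,g\rangle$ is a finitely generated nilpotent group acting on $\R^2=\Sp\setminus\{\infty\}$, with $H$ normal and $G/H\cong\Z$.

\begin{lem}\label{l:collapse}
Let $X\subset\Fix(H)\setminus\Fix(g)$ be closed and $g$-invariant. Suppose that $X$ or $\Fix(g)$ is compact and non-empty. Then some $G$-invariant component $M$ of $\R^2\setminus X$ meets $\Fix(g)$ and has the property that the only $g$-invariant component of $\Sp\setminus M$ is that of $\infty$.
\end{lem}
\begin{proof}
By Brouwer's theorem $\Fix(g)\ne\emptyset$. Finitely many components of $\R^2\setminus X$ meet $\Fix(g)$. They are $g$-invariant, and $H$-invariant by \cite{BK}. Choose one, $M$, that separates no other from $\infty$. By \cite{CL}, a bounded invariant component of $\Sp\setminus M$ would contain a fixed point of $g$, contrary to this choice.
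\end{proof}

By Moore's theorem, collapsing the components of $\Sp\setminus M$ gives a new sphere with a $G$-action. In it, $M$ is the complement of a totally disconnected set $E\subset\Fix(H)$, and $\infty$ is the only point of $E$ fixed by $g$.

\begin{pro}\label{p:lift}
Let $X\subset\Fix(H)\setminus\Fix(g)$ be a non-empty finite union of minimal sets of $g$. Then $G$ lifts to the universal cover of a component of $\R^2\setminus X$ so that $\Fix(\tilde g)$ is compact and non-empty. If $X$ is totally disconnected, we can also require one of the following:
\begin{itemize}
\item[(i)] $\Fix(\tilde H)$ is compact;
\item[(ii)] $\tilde H$ commutes with a deck transformation represented by a simple closed curve $c_X$, which encloses a non-empty invariant subset of $X$ and no other point of $X$.
\end{itemize}
\end{pro}
\begin{proof}
Take $M$ and $E$ as above. If $E=\{\infty\}$, then $M$ is a bounded disc and we are done. Otherwise $E$ is a finite union of minimal sets and has at least three points.

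Suppose that $G$ preserves a multicurve, which we take to be a single orbit. If it has one curve, collapse the side containing $\infty$. If it has several, their bounded sides are disjoint and cyclically permuted by $g$, and we collapse each of them. We obtain an action by mapping classes on a new marked sphere of the same kind. The pair (number of infinite minimal sets, number of isolated points) decreases lexicographically. So we eventually reach a marked set $E_W$ with no invariant multicurve. It corresponds to a subsurface $W\subset M$ that is invariant up to isotopy.

If $E_W$ is infinite, $H$ is trivial rel $E_W$ by Corollary~\ref{c:key}, which only involves isotopy classes. Lemma~\ref{l:index} gives an essential non-peripheral class of $g$ rel $E_W$. Its fixed subgroup is trivial. Indeed, a non-trivial element would fill an invariant subsurface of finite type, whose boundary would give an invariant multicurve. Let $\alpha(g)$ be the automorphism defined by this class and put $\alpha(H)=1$.

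If $E_W$ is finite, let $\Theta$ be the model of $G$. If its torsion subgroup is non-trivial, that subgroup is a rotation group with a unique fixed point $z\ne\infty$. Otherwise $\Theta$ is cyclic, and has a fixed point $z\ne\infty$ by Brouwer's theorem. In both cases $\Theta$ fixes $z$, so $z\notin E_W$. Let $\alpha$ be the action on the fundamental group based at $z$. The image of $g$ in $\Theta$ is non-trivial.

In either case Lemma~\ref{l:transfer} gives the lift. If $\alpha(H)=1$, then (ii) holds for the curve of $W$ around $\infty$. Otherwise $E_W$ is finite and some $h\in H$ is pseudo-Anosov on $W$. For any $A\subset E$ with one point over each point of $E_W$, the class defined by $\tilde h$ rel $A$ is non-peripheral. So its class rel $E$ does not accumulate on $A$. Every point of $E$ lies in some such $A$. Hence this class is compactly covered and (i) holds.
\end{proof}

\subsection{Reduction step}
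Take a central series $1=G_0<\dots<G_n=G$ with infinite cyclic factors. We prove Theorem~\ref{C} by induction on $n$. The case $n=1$ is Brouwer's theorem. Write $H=G_{n-1}$, $G=\langle H,g\rangle$ and $J=\langle G_{n-2},g\rangle$. Both $H$ and $J$ are normal, of Hirsch length $n-1$. The induction hypothesis has three consequences, for any action on a plane.

\begin{itemize}
\item[(P1)] \emph{Let $i<n$, and let $K\subset\Fix(G_{i-1})\setminus\Fix(G_i)$ be compact, non-empty and $G_i$-invariant. Then some fixed point of $G_i$ is not peripheral to $\infty$ rel $K$.} Indeed, apply Proposition~\ref{p:lift} to $G_i$ and a minimal subset of $K$. The lift has a fixed point, by Theorem~\ref{C} applied along a subnormal series that starts at the element with compact fixed point set. This fixed point has trivial fixed subgroup relative to the minimal subset.
\item[(P2)] \emph{If $G$ has a bounded orbit, $\Fix(H)$ contains a $G$-minimal set.} Indeed, let $i<n$ and let $K\subset\Fix(G_{i-1})$ be compact, non-empty and $G$-invariant. The fixed points of $G_i$ that lie in $K$ or are not peripheral to $\infty$ rel $K$ form a compact $G$-invariant set. It is non-empty by (P1).
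\item[(P3)] \emph{If $\Fix(g)$ is compact and non-empty, so is the $G$-invariant set $\Fix(J)$.} Use a subnormal series from $\langle g\rangle$ to $J$.
\end{itemize}

Suppose that $G$ has a bounded orbit but no fixed point. By (P2) and Proposition~\ref{p:lift}, we may assume that $\Fix(g)$ is compact and non-empty. By Lemma~\ref{l:collapse} with $X=\Fix(H)$, we may also assume that $F=\Fix(H)$ is totally disconnected.

Let $\mathcal X$ be the directed set of non-empty finite unions of minimal sets in $F$. For each $X\in\mathcal X$, choose a lift as in Proposition~\ref{p:lift}. By (P3), $\Fix(\tilde J)$ is non-empty, and it projects homeomorphically onto a $G$-invariant union of classes of $J$ rel $F$. There are finitely many such classes. Replacing $\mathcal X$ by a cofinal subset, we may assume that this projection is a fixed compact set $L$.

For $X\subset X'$, consider the natural map between the universal covers that matches the points of $\Fix(\tilde J)$ over a given point of $L$. It is $J$-equivariant, so it matches the two copies of $L$. Hence it is $G$-equivariant. The projections of $\Fix(\tilde H)$ therefore decrease with $X$. They are $G$-invariant, disjoint from $X$, and non-empty by (P2). If (i) held cofinally, their intersection would contain a minimal subset of $F$ disjoint from every $X$. So we may assume that (ii) always holds.

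\subsection{End of the proof}
Call a finite set $Y\subset F\cup\{\infty\}$ with $\sharp Y\ge2$ \emph{flat} if $H$ has a lift to the universal cover of $\Sp\setminus Y$ that commutes with the deck group and has bounded orbits over $L$. This \emph{flat lift} is unique. A pair $(Y,z)$ is \emph{admissible} if $Y$ is flat, $z$ is detached from $Y$, and the flat lift fixes the preimages of $z$. It is \emph{terminal} if in addition $Y\cup\{z\}$ is not flat. These properties are $g$-invariant, and they are locally constant by Lemma~\ref{l:loc}.

\begin{lem}\label{l:ext}
If $Y$ is flat and recurrent, there is a recurrent admissible pair $(Y,z)$.
\end{lem}
\begin{proof}
The flat lift preserves a compact set over $L$. The lift of $G_{n-2}$ fixes it pointwise, since $G_{n-2}$ fixes $L$ and the orbits are bounded. By (P1) and Lemma~\ref{l:det}(1), some pair $(Y,z)$ is admissible.

The orbit closure $\Omega$ of $Y$ is minimal, so it consists of tuples of distinct points. By Lemma~\ref{l:det}(2) and local constancy, the admissible pairs over $\Omega$ form a compact invariant set. Any minimal subset of it projects onto $\Omega$.
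\end{proof}

\begin{lem}\label{l:term}
If $(Y,z)$ is terminal and $Y\cup\{z\}\subset X\cup\{\infty\}$ with $X\in\mathcal X$, then $c_X$ does not separate $Y$.
\end{lem}
\begin{proof}
Put $Z=Y\cup\{z\}$. The group $H$ is trivial rel $Z$. Write $\hat h$ for the identity lift of $h$ to the universal cover of $\Sp\setminus Z$. The lift chosen for $X$ induces there a lift $h\mapsto T(h)\hat h$, with $T(h)$ in the deck group. It preserves a compact set projecting onto $L$. As $Z$ is not flat, some $T(h)$ is non-trivial.

When $z$ is filled in, $\hat h$ becomes the flat lift. Boundedness of orbits then shows that $T(h)$ becomes trivial. The class of $c_X$ commutes with $T(h)$, so the two lie in a common cyclic group. Thus $c_X$ is trivial in the free group $\pi_1(\Sp\setminus Y)$.
\end{proof}

Fix a minimal set $X_0\subset F$, which we may assume lies in every $X$. Put $\eta=d(X_0,\infty)/2$ in the spherical metric. Each $c_X$ separates a recurrent pair $Y_X\subset X\cup\{\infty\}$ of diameter at least $\eta$. If $X_0$ is inside $c_X$, take $(x_0,\infty)$ with $x_0\in X_0$. Otherwise take a recurrent pair $(x_0,x)$ with $x_0\in X_0$ and $x\in X$ inside $c_X$; then $(x_0,x)$ or $(x,\infty)$ works.

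The pair $Y_X$ is flat, as the lift chosen for $X$ shows. Apply Lemma~\ref{l:ext} repeatedly, as long as the set obtained is flat. By Lemma~\ref{l:det}(2), the tuples are $\delta$-separated for some $\delta$ independent of $X$. So $Y_X$ extends to a recurrent $\delta$-separated terminal pair $(Y,z)$ with $Y_X\subset Y$.

The $\delta$-separated tuples in $F\cup\{\infty\}$ form a compact set. So there is $\epsilon>0$ such that the terminal ones remain terminal after an $\epsilon$-perturbation in $F\cup\{\infty\}$. Pass to a cofinal subset of $\mathcal X$ on which the pairs $Y_X$ are mutually $\epsilon$-close. Take the terminal pair built from one $Y_X$. Its points lie in minimal sets, hence in $X'\cup\{\infty\}$ for some $X'$ in this subset. Replacing $Y_X$ by $Y_{X'}$ gives a terminal pair that contradicts Lemma~\ref{l:term} for $X'$. This proves Theorem~\ref{C}. \qed

\smallskip
Applying Theorem~\ref{C} along a subnormal series gives the following.

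\begin{cor}\label{c:plane}
A finitely generated nilpotent group acting on the plane has a global fixed point if one of its elements has a compact non-empty fixed point set.
\end{cor}

\section{Derived groups and annular dynamics}\label{s:ann}
Let $S$ be a closed hyperbolic surface with deck group $\Gamma$, and let $G<\Homeo_0(S)$ be finitely generated and nilpotent. An orbit in $S$ is \emph{bounded} if the corresponding orbits of the identity lifts in $\tilde S$ are bounded.

\begin{defi}
A closed $G$-invariant set $K\subset\Fix_c(G')$ is \emph{good} if the union of its minimal sets is dense in it. A closed $v$-invariant set is \emph{$v$-free} if it misses $\Fix_c(v)$ and the points with unbounded $v$-orbit are dense in it. The empty set has both properties.
\end{defi}

\begin{lem}\label{l:der}
If $K$ is good, then $G'$ is trivial rel $K$.
\end{lem}
\begin{proof}
The action on $K$ is abelian. So, as in section~\ref{s:red}, tuples lying in minimal sets are dense in $K^k$. By Theorem~\ref{t:bcl} and Lemma~\ref{l:loc}, it suffices to consider such a tuple $A$ of distinct points.

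Its orbit closure is compact in the configuration space. Using finitely many charts, identify each $(S,w(A))$ with $(S,A)$. The generators of $G$ then induce only finitely many mapping classes of $(S,A)$. So for $c\in G'$, the class of $c^n$ rel $A$ has word length $o(n)$. By \cite{FLM}, the class of $c$ has finite order. It belongs to the pure braid group of $S$, which is torsion-free.
\end{proof}

\begin{lem}\label{l:fixsub}
Let $v\in\Homeo_0(S)$, and let $K$ be a closed invariant set in which unbounded orbits are dense. Let $\Pi$ be the fixed subgroup of a class rel $K$ contained in $\Fix_c(v)$. Then $\Pi$ injects into $\Gamma$. If it is not cyclic, it is the fundamental group of a compact subsurface of $S\setminus K$ that is incompressible in $S$.
\end{lem}
\begin{proof}
A non-trivial element of the kernel lifts to a loop in $\tilde S$. This loop is non-trivial, and invariant up to homotopy, in the complement of the preimage $\tilde K$ of $K$. The subsurface that it fills is invariant up to isotopy. So its outer boundary encloses a non-empty, bounded, relatively open invariant subset of $\tilde K$. This is a contradiction.

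Let $\Pi_0<\Pi$ be finitely generated and non-abelian, and let $W\subset S\setminus K$ be the smallest compact incompressible subsurface carrying it. The class induced by $v$ on $W$ fixes a filling family of loops, so it has finite order $k$. Then $v^k$ acts on $\pi_1(W)$ by an inner automorphism fixing $\Pi_0$, hence trivially. By the first paragraph applied to $v^k$, the group $\pi_1(W)$ injects into $\Gamma$. Since $v$ acts trivially on $\Gamma$, we get $\pi_1(W)<\Pi$. Finally, increasing chains of incompressible subsurfaces of $S$ stabilize up to isotopy.
\end{proof}

Return to the setting of section~\ref{ss:cycles} with $\Sigma={\mathbb C}^*$. Let $(v_t)$ be an isotopy from the identity to $v$ that lifts to $\tilde v$. An $\epsilon$-cycle $O=(y_i)$ defines a loop, made of trajectories and short jumps. For $x\in Z$, the paths $v_t(y_i)/v_t(x)$ likewise define a loop in ${\mathbb C}\setminus\{0,1\}$.

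\begin{defi}
The point $x$ is \emph{above} $O$ if the latter loop is homologous to a multiple of a small circle around $0$. It is \emph{below} $O$ if the same holds with $\infty$ in place of $0$. It is above (below) $C$ if, for some $\epsilon$, it is above (below) every $\epsilon$-cycle in $C$.
\end{defi}

These properties are locally constant in $x$, with locally uniform $\epsilon$. Suppose that $x$ is peripheral to $\infty$ for $v'$ rel $O$. Then some ray from $x$ to $\infty$ is invariant up to proper homotopy in the complement of $O$. For an isotopy fixing $x$, the trajectories of $O$ have zero algebraic intersection with this ray. So $x$ is above each cycle in $O$. In the same way, a point peripheral to $0$ is below each of them.

\begin{lem}\label{l:torus}
Let $\Sigma$ be a complete hyperbolic surface without cusps that is not simply connected. Let $v,w$ be homeomorphisms with given isotopies from the identity. Let $K,K'$ be disjoint compact sets, invariant under both, and consisting of contractible fixed points of $v$ and of $w$ respectively. Suppose that $[v,w]$ is trivial rel $K\cup K'$. For small $\epsilon$, let $O\subset K$ and $O'\subset K'$ be non-contractible $\epsilon$-cycles of $w$ and of $v$ respectively. Then:
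\begin{enumerate}
\item the closed geodesics of $O$ and $O'$ do not cross;
\item if $\Sigma$ is an annulus, it cannot happen that a point of $O$ is above $O'$ and a point of $O'$ is above $O$. The same holds for ``below''.
\end{enumerate}
\end{lem}
\begin{proof}
Work in the space of pairs of distinct points of $\Sigma$. For $(x,y)\in K\times K'$, the isotopies give a loop with vertices $(x,y)$, $(wx,y)$, $(wx,vy)$, $(x,vy)$. As $[v,w]$ is trivial rel $\{x,y\}$, this loop is the trace of a loop of homeomorphisms, so it is central. Its first coordinate is contractible. Hence it lies in the center of $\pi_1(\Sigma\setminus\{x\})$ and is trivial. The analogous rectangles involving jumps are trivial for small $\epsilon$.

Together these rectangles define a map of a torus into the space of pairs. On one circle the coordinates follow $O$ and a contractible loop. On the other they follow a contractible loop and $O'$.

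Lift this map to $(\Phi_1,\Phi_2):\R^2\to\tilde\Sigma\times\tilde\Sigma$. Then $\Phi_1(s,t)$ is at bounded distance from a parametrized axis $a(s)$ of $O$, and $\Phi_2(s,t)$ from an axis $a'(t)$ of $O'$. Any pair of axes can be obtained. If they cross, the direction from $\Phi_1$ to $\Phi_2$ has degree $\pm1$ on the boundary of a large square. This is impossible since $\Phi_1\ne\Phi_2$ everywhere, and (1) follows.

For (2), apply $(x,y)\mapsto y/x$ to the torus. We obtain commuting elements of the free group $\pi_1({\mathbb C}\setminus\{0,1\})$. Their homology classes would be non-zero multiples of the circles around $0$ and $\infty$, which are linearly independent.
\end{proof}

\section{Proof of Theorem \ref{B}}\label{s:B}
We keep the notation of section~\ref{s:ann}. A non-empty set $V\subset G$ is \emph{generic} if its image in $(G/G')\otimes{\mathbb Q}$ is not covered by finitely many proper subspaces. We prove a relative statement, which is suited to induction.

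\begin{pro}\label{p:rel}
Let $K_0$ be good, and let $\tilde G$ be a lift of $G$ to the universal cover of a component $M$ of $S\setminus K_0$. Assume that it covers the identity lift to $\tilde S$, and that the elements of $G'$ are lifted by isotopies rel $K_0$. Let $\Pi$ be a group of deck transformations commuting with $\tilde G$. Suppose that, for all $v$ in a generic set $V$, the set $K_0$ is $v$-free and the class defined by $\tilde v$ has fixed subgroup $\Pi$ and negative index. Then $\Fix(\tilde G)\ne\emptyset$.
\end{pro}
\begin{proof}
We use induction on the Hirsch length. Suppose that $\Fix(\tilde G)=\emptyset$. By Theorem~\ref{C}, $\tilde G$ has no bounded orbit. So no $v\in V$ generates a finite index subgroup, and $e=\mathrm{rank}(G/G')$ is at least $2$. Discard from $V$ the elements of finite order modulo $G'$.

By Corollary~\ref{c:plane}, $\Pi\ne1$. By Lemma~\ref{l:fixsub}, the surface $\Sigma=\tilde M/\Pi$ has finite type and $\Pi$ injects into $\Gamma$. So, over a compact subset of $\Sigma$, boundedness in $\tilde M$ and in $\tilde S$ agree. The group $G$ acts on $\Sigma$ by maps isotopic to the identity. It acts in the same way on the annuli $\An=\tilde M/\langle T\rangle$, of which we take one for each conjugacy class of maximal cyclic subgroups $\langle T\rangle<\Pi$. We identify the compact set $Z_v=\Fix(\tilde v)/\Pi$ with its homeomorphic image in $M$.

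\emph{Step 1: fixed points of $G'$.} Fix $v\in V$ and a good $v$-free set $K\supset K_0$. Let $F_K$ be the set of $x\in Z_v$ such that $G'$ is trivial rel $K\cup\{x\}$. It is $G$-invariant, and compact by Lemma~\ref{l:loc}. On $F_K$, the action of $G$ respects equivalence, fixed subgroups and peripherality for $v$, as well as the relations above and below. This is because the conjugates of $v$ lie in $vG'$.

We claim that a class $N\subset Z_v$ rel $K$ meets $F_K$ if it is compactly covered or has negative index. Take the lift of $v$ defined by $N$, and lift $G'$ by the isotopies of Lemma~\ref{l:der}. Two such lifts of $c\in G'$ differ by a central deck transformation that is trivial in $\Gamma$. So they coincide, by Lemma~\ref{l:fixsub} for $v^2$. We thus obtain a lift of $G_1=\langle G',v\rangle$, whose fixed points project to $N\cap F_K$.

If $N$ is compactly covered, apply Corollary~\ref{c:plane}. If it has negative index, apply the induction hypothesis to $G_1$, the set $K$ and the generic subset $vG'$ of $G_1$. Indeed, $G_1$ has smaller Hirsch length, and $K$ is good for this normal subgroup. All elements of $vG'$ are isotopic to $v$ rel $K$, and contractible fixed points stay away from $K$ during the isotopies. So they have the same fixed subgroup and index.

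\emph{Step 2: extremal minimal sets.} A \emph{test set} for $v$ is a non-empty finite union $C$ of $G$-minimal sets in one of the annuli $\An$, whose preimage is fixed by $\tilde G'$ and whose image in $S$ is $v$-free. We claim that there is a $G$-minimal set $K_v\subset F_{K_0}$ such that
\begin{equation}\label{e:ext}
\text{for each test set $C\subset\An$, each point of $\An$ over $K_v$ is above or below $C$.}
\end{equation}
Consider finitely many test sets $C_\An$. Taking unions, we may assume that they lie in different annuli. Let $K$ be the union of $K_0$ and their images. The points of $F_K$ with the required property for these sets form a compact invariant set. By compactness, it suffices to show that it is non-empty.

Let $B_\An\subset\An$ be the compact set $B$ of section~\ref{ss:cycles} for $C_\An$. The projection $\bigsqcup B_\An\to Z_v$ is injective. Otherwise the preimages in $\tilde M$ of two such sets would meet, for two distinct maximal cyclic subgroups of $\Pi$. Their intersection is compact, by proper discontinuity, and is a union of classes relative to the preimage of $K$. These project to compactly covered classes. By Step 1, the part of the intersection over $F_K$ is non-empty. It is compact and $\tilde G$-invariant, a contradiction.

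Fix a small $\epsilon$ and finitely many $\epsilon$-cycles in each $C_\An$. By Lemma~\ref{l:index} and injectivity, the images of the sets $B'_\An$ have non-negative total index. So their complement in $Z_v$ contains a class $N$ rel $K$ of negative index. Each point of $\An$ over $N$ is above all the chosen cycles of $C_\An$ or below all of them. There are finitely many classes, so one $N$ works for all finite choices of cycles. By Step 1, $N$ meets $F_K$. This proves the claim.

\emph{Step 3: an independent family.} Choose $v_1,v_2,\dots$ in $V$ so that any $e$ of them are independent modulo $G'$, and put $K_i=K_{v_i}$. The elements whose orbits on $K_i$ are uniformly bounded form a subgroup containing $G'$. It has infinite index, so it contains at most $e-1$ of the $v_j$. For every other $j$, minimality and Baire's theorem show that $K_i$ is $v_j$-free. By Ramsey's theorem, we can pass to an infinite subsequence such that $K_i$ is $v_j$-free whenever $i\ne j$.

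\emph{Step 4: most $K_i$ lie in annuli.} Call $K_i$ \emph{axial} if it is the image of a $G$-minimal set $C_i$ in one of the annuli. Consider a finite family of non-axial sets $K_i$. We bound its size.

Let $K^i$ be the union of $K_0$ and the members of the family other than $K_i$. Let $\tilde K_i\subset\tilde M$ be the preimage of $K_i\subset\Sigma$. Choose a class $\tilde N$ of $\tilde v_i$, relative to the preimage of $K^i$, that meets $\tilde K_i$. Let $\Lambda$ be the stabilizer of $\tilde N\cap\tilde K_i$ in $G\times\Pi$. It projects onto a finite index subgroup $G_i$ of $G$, with kernel the fixed subgroup $\Pi_i$ of the corresponding class rel $K^i$.

If $\Pi_i$ were cyclic or trivial, $\Lambda$ would be solvable. Its image in $\Pi$ would then be cyclic, and $K_i$ would be axial. So Lemma~\ref{l:fixsub} gives $\Pi_i=\pi_1(W_i)$ with $W_i\subset S\setminus K^i$. This group is its own normalizer in $\Gamma$, so $\Lambda=G_i\times\Pi_i$. By injectivity into $\Gamma$, the group $G_i$ fixes every loop of $W_i$ up to free homotopy in $S\setminus K^i$.

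On $\tilde K_i$, take the equivalence relation generated by $\bigcap_jG_j$ and by $\epsilon$-proximity. For small $\epsilon$, some equivalence class $D_i$ lies in $\tilde N$. Its stabilizer $\Delta_i<\Pi_i$ acts cocompactly on it, and is not cyclic because $K_i$ is not axial.

Let $j\ne i$ and let $\tilde\beta\subset\tilde S$ be any lift of a primitive loop of $W_j$. If $\epsilon<d(K_i,W_j)$, any path between two points of the image of $D_i$ in $\tilde S$ has zero algebraic intersection with $\tilde\beta$. So no axis of $\Delta_i$ crosses the axis of $\tilde\beta$. Choosing distinct closed geodesics from the groups $\Delta_i$, we get pairwise disjoint closed geodesics in $S$. Their number is bounded in terms of $S$. Hence we may assume that all the $K_i$ are axial.

\emph{Step 5: the contradiction.} For $j\ne i$ and every $\epsilon$, the set $C_i$ contains a non-contractible $\epsilon$-cycle of $v_j$. Otherwise, deleting cycles from orbit segments would show that all $v_j$-orbits in $C_i$ are bounded. By Lemmas~\ref{l:der} and~\ref{l:torus}(1), the closed geodesics of $\Sigma$ associated with the annuli are pairwise disjoint or equal. So there are finitely many of them, and three sets $C_1,C_2,C_3$ lie in the same annulus.

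By \eqref{e:ext} and minimality, each $C_i$ is entirely above or entirely below the union of the other two, for $v_i$. Two of them are on the same side. This contradicts Lemma~\ref{l:torus}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
By compactness, we may assume that $G$ is finitely generated. If $S$ is closed and orientable, apply Proposition~\ref{p:rel} with $K_0=\emptyset$, $\Pi=\Gamma$ and $V=G$. The index is $\chi(S)$.

Otherwise let $S'$ be the orientation double cover of $S$, with the two preimages of each boundary point identified. It is closed, connected and oriented, and $\chi(S')=2\chi(S)$. Homeomorphisms and isotopies of $S$ lift canonically to orientation-preserving ones of $S'$. Contractible fixed points project to contractible fixed points.
\end{proof}

\section{Proof of Theorem \ref{A}}\label{s:A}
\subsection{Reduction step}
For $H<G$, the points whose $H$-orbit has at most $m$ elements form a compact set. So does its intersection with $\Fix_c(H\cap\Homeo_0(S))$. As in \cite{R2}, we may therefore assume that $G$ is finitely generated.

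Pass to the surface $S'$ above or, if $S$ is closed and orientable, to the orientation-preserving subgroup. We see that it suffices to treat orientation-preserving actions on closed oriented surfaces. We prove the bound $2$ for the sphere and $\max(|\chi(S)|,4)$ for $\chi(S)<0$. Lemma~\ref{l:transfer} and Corollary~\ref{c:plane} give the following principle.

\begin{itemize}
\item[(M)] Suppose that a group preserves a finite type subsurface up to isotopy, and its model there is non-trivial and fixes an interior point. Then the group has a global fixed point. In $S$ with $\chi(S)<0$, this point is contractible for the elements isotopic to the identity.
\end{itemize}

\subsection{The sphere}
Suppose that $G$ preserves a compact set $K$ and, up to isotopy rel $K$, a disc $D$ with at least two points of $K$ on each side of $\partial D\subset\Sp\setminus K$. Then $G$ has a fixed point. Indeed, it lifts to the universal cover of the component of $\Sp\setminus(K\setminus D)$ containing $D$, preserving a copy of $K\cap D$, and Theorem~\ref{C} applies.

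We first find a finite orbit, by induction on the Hirsch length. Up to finite index, $G=\langle H,g\rangle$ with $G/H\cong\Z$ and $\Fix(H)\ne\emptyset$. Let $K\subset\Fix(H)$ be minimal, and assume that it is infinite. Take $y\in\Fix(g)$ and its component $M$ in $\Sp\setminus K$. Collapse the components of $\Sp\setminus M$ to obtain a minimal set $E$.

If $E$ is a point, apply Corollary~\ref{c:plane} to $M$. If $E$ is finite with several points, or if there is an invariant multicurve, the first paragraph applies to a finite index subgroup. Otherwise $H$ is trivial rel $E$, and the class of $y$ is compactly covered, as in Proposition~\ref{p:lift}. Then Corollary~\ref{c:plane} applies in $\tilde M$.

Now take a finite orbit with at least three points. Collapse the smaller sides of invariant multicurves for as long as possible. If we meet a single invariant curve, the subgroup preserving its sides has a fixed point. Otherwise we reach a model $\Theta$ that is transitive on at least three punctures. Either $\Theta$ is cyclic and has a fixed point, or it has a central rotation and preserves its two poles. These points are not punctures, and (M) gives an orbit with at most two points.

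\subsection{Orbits of models}
\begin{lem}\label{l:pa}
Let $\phi$ be a pseudo-Anosov homeomorphism of a compact surface $W$ with non-empty boundary and $d=|\chi(W)|\ge2$. Then $\phi$ has an interior periodic point of period at most $d$.
\end{lem}
\begin{proof}
Suppose not. The polynomial $D(z)=\det(1-z\phi_*|H_1(W))$ has degree $d+1$ and satisfies $z^{d+1}D(1/z)=\varepsilon D(z)$ with $\varepsilon=\pm1$. Let $R=\prod(1-z^{\ell_i})$, where the $\ell_i$ are the lengths of the cycles of $\phi$ on the stable prongs at the boundary. Put $P=(1-z)R$. The boundary contributes to the Lefschetz number of $\phi^n$ minus the number of these prongs fixed by $\phi^n$. Hence
\[ D\equiv P \pmod{z^{d+1}}. \]
By the Euler--Poincar\'e formula, $\deg R+\sum(p_x-2)=2d$, where $p_x\ge3$ is the number of prongs at an interior singularity $x$.

If there are interior singularities, there are more than $d$ of them. Then $\deg P\le d$ and $D=P+\varepsilon z^{d+1}$. As $P$ has a double root at $1$, we get $D(1)=\varepsilon$ and $D'(1)=\varepsilon(d+1)$. But the symmetry of $D$ then forces $\varepsilon=1$ and $2D'(1)=(d+1)D(1)$, a contradiction.

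So $\deg R=2d$, and $z^{2d+1}P(1/z)=\eta P(z)$ with $\eta=\pm1$. The two symmetries and the congruence give
\begin{equation}\label{e:poly}
P=(1+\eta\varepsilon z^d)D-\varepsilon z^d(z+\eta).
\end{equation}
Suppose that $\phi$ has at least two orbits of boundary components. Then $D=(1-z)\Delta$ with $\Delta\in\Z[z]$, and \eqref{e:poly} at $z=1$ gives $\eta=-1$. Dividing by $1-z$ and evaluating at $1$, we get $0=(1-\varepsilon)\Delta(1)+\varepsilon$. This fails modulo $2$.

Thus $\phi$ is transitive on the boundary components, and $R=(1-z^\ell)^s$ with $\ell s=2d$. By the symmetry of $D$, the coefficients of $z$ and $z^d$ in $P$ have the same absolute value. If $\ell=1$, this says that $2d+1=\binom{2d+1}{d}$, which is false. If $\ell\ge2$, the first coefficient is $-1$, while the second is $0$ or $\pm\binom sj$ with $0<j<s$. This is again a contradiction.
\end{proof}

\begin{pro}\label{p:model}
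Let $\Theta$ be a nilpotent model on a compact surface $W$. It has an interior orbit with at most $|\chi(W)|$ points, except that the bound is $2$ for the one-holed torus and $4$ for the closed surface of genus two. The orbit can be chosen with non-trivial stabilizers, unless $\Theta$ is finite and acts freely.
\end{pro}
\begin{proof}
The last assertion follows by taking a smallest interior orbit. For the one-holed torus, $\Theta$ lies in $\langle A,-I\rangle$ for some $A\in SL_2(\Z)$. Since $\det(A-I)+\det(A+I)=4$, there is $x\ne0$ in the torus with $Ax=\pm x$. We exclude this surface from now on.

Let $Q$ be the torsion subgroup of $\Theta$. Let $O=W/Q$ be the quotient orbifold, and put $\kappa=|\chi(W)|/\sharp Q$. It suffices to find an orbit of $\Theta/Q$ consisting of $n$ interior points of order $m$ with $n/m\le\kappa$. If $O$ has cone points and its underlying surface is not a disc or a sphere, any orbit of cone points works, since $n/m\le n(1-1/m)\le\kappa$.

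By nilpotency, for each prime $p$ dividing $\sharp Q$ there is a surjection $Q\to\Z/p$ invariant under conjugation by $\Theta$. Evaluating it on the loops around the cone points gives the following.

\begin{itemize}
\item[($*$)] If $O$ is a sphere and the cone points of order divisible by $p$ form one orbit, then $p$ divides their number.
\end{itemize}

\emph{Suppose $\Theta=Q$.} If there are no cone points, then $\kappa\ge1$. Otherwise take a cone point of maximal order $m$. For a disc, $m\kappa<1$ happens only for the orders $(2,3)$. Then $Q=\Z/6$ and $W$ is a one-holed torus. For a sphere it happens only for
\[ (2,2,2,3),\ (2,5,5),\ (2,5,6),\ (3,3,4),\ (3,3,5),\ (3,4,4), \]
for $(2,3,m)$ with $7\le m\le11$, and for $(2,4,m)$ with $5\le m\le7$. In each case some prime divides exactly one order, contrary to ($*$).

\emph{Suppose $\Theta/Q=\langle\phi\rangle\cong\Z$.} First assume that there are no cone points. Use \cite{Ni,DL} if $O$ is closed, and Lemma~\ref{l:pa} if it has boundary and $\kappa\ge2$. In the remaining case $O$ is a one-holed torus and $Q\ne1$. An invariant surjection $Q\to\Z/p$ shows that $p$ divides $\det(\phi_*-I)$. So $\phi$ has an interior fixed point.

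Finally, let $O$ be a disc with at least three cone points or a sphere with at least four. These are the only cases left, as $\phi$ is pseudo-Anosov. Then $\phi$ has an interior fixed point, so we may assume $\kappa<1$. This leaves the sphere with four or five cone points and the disc with three.

For the sphere with four, let $m\ge3$ be the maximal order. If $m\ge4$, an orbit of $n$ points of order $m$ satisfies $\kappa-n/m\ge n(1/2-2/m)\ge0$. If $m=3$ and there are $r$ points of order $3$, then $\kappa=r/6$. By ($*$) for $p=3$ and $p=2$, these points are not a single orbit. So some orbit has $n\le r/2$.

In the other two cases $\kappa\ge1/2$, so a fixed cone point suffices. So does an orbit of two points of order at least $3$, as then $\kappa\ge5/6$. A cycle of length five is excluded by ($*$) and $\kappa<1$. The only remaining possibility with $\kappa<1$ is that all orders are $2$ and $\phi$ permutes three cone points cyclically.

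Then $Q$ is a $2$-group, and $\phi$ acts unipotently on its Frattini quotient. So these three generators have the same image there. For the disc we get $Q=\Z/2$, and $W$ is a one-holed torus. For the sphere, $Q$ is generated by the other two involutions. Their product is congruent to an involution modulo the Frattini subgroup. Hence $\sharp Q\le4$, and $W$ has genus two. The fixed point of $\phi$ gives an orbit with at most four points.
\end{proof}

Now let $\chi(S)<0$, and consider the pieces of the image of $G$ in the mapping class group of $S$. If the orbit of a piece $W$ has $k$ elements, then $k|\chi(W)|\le|\chi(S)|$.

\subsection{First case: some model is infinite or does not act freely}
Proposition~\ref{p:model} and (M) give the required orbit, unless $W$ is a one-holed torus with $2k>\max(|\chi(S)|,4)$. In that event $k$ is the genus of $S$ and $k\ge3$. The dual graph is a tree, the tori are its leaves, and the other pieces are planar.

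Choose a planar piece $W'$ with at most one planar neighbor. It is adjacent to at least two tori, and its stabilizer permutes these transitively. If its model is finite, it contains a non-trivial central rotation, whose poles form an invariant pair. If $W'$ has a planar neighbor, that hole is one pole, and the other pole is fixed by the model and so is interior. If it has none, its $k\ge3$ holes form one orbit and both poles are interior. So the model of $W'$ is infinite or does not act freely, and we use $W'$ in place of $W$.

\subsection{Second case: all models are finite and act freely}
Fix a piece $W$. The subgroup $G_1$ of elements that preserve $W$ and induce the trivial class on it contains $G\cap\Homeo_0(S)$. Its index is at most $k|\chi(W)|\le|\chi(S)|$.

Lift $G_1$ to $\tilde S$ so that it commutes with $\pi_1(W)$. It then acts, by maps isotopic to the identity, on the compactification $\hat W$ of $\tilde S/\pi_1(W)$ by circles at infinity. Theorem~\ref{B} gives a global contractible fixed point in $\hat W$.

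Since the multicurve is canonical and all models are finite, each curve of $\partial W$ is twisted by some element of $G_1$ that is isotopic to a multitwist. The lift of this element has non-zero translation number on the corresponding circle of $\partial\hat W$ (see \cite[section 4.1]{R2}). So the fixed point is interior. It projects to a point of $\Fix(G_1)\cap\Fix_c(G\cap\Homeo_0(S))$.

\subsection{Optimality}
In genus at least three, Nielsen \cite{Ni} constructed orientation-preserving homeomorphisms with no period smaller than $|\chi(S)|$.

For genus two, take five points $a_1,a_2,a_3,b,c$ on the sphere. Consider the $(\Z/2)^2$-cover branched over them, with monodromy $(1,1)$ at each $a_i$, $(1,0)$ at $b$ and $(0,1)$ at $c$. It has Euler characteristic $-2$. An orientation-preserving homeomorphism $\phi$ that induces the permutation $(a_1\,a_2\,a_3)(b\,c)$ lifts to this cover. The lifts of its powers form a quotient of $(\Z/2)^2\rtimes\Z$, where $\Z$ exchanges the factors. This group is nilpotent. Orbits over the $a_i$ have six points, and all other orbits have at least four. \qed

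\begin{thebibliography}{FHP2}
\bibitem[BCL]{BCL} F. B\'eguin, S. Crovisier and F. Le Roux, \emph{Fixed point sets of isotopies on surfaces}, J. Eur. Math. Soc. 22 (2020); arXiv:1610.00686.
\bibitem[BLM]{BLM} J. Birman, A. Lubotzky and J. McCarthy, \emph{Abelian and solvable subgroups of the mapping class group}, Duke Math. J. 50 (1983).
\bibitem[Bo1]{Bo1} C. Bonatti, \emph{Un point fixe commun pour des diff\'eomorphismes commutants de $S^2$}, Ann. of Math. 129 (1989).
\bibitem[Bo2]{Bo2} C. Bonatti, \emph{Diff\'eomorphismes commutants des surfaces et stabilit\'e des fibrations en tores}, Topology 29 (1990).
\bibitem[BK]{BK} M. Brown and J. Kister, \emph{Invariance of complementary domains of a fixed point set}, Proc. Amer. Math. Soc. 91 (1984).
\bibitem[CL]{CL} M. Cartwright and J. Littlewood, \emph{Some fixed point theorems}, Ann. of Math. 54 (1951).
\bibitem[DL]{DL} W. Dicks and J. Llibre, \emph{Orientation-preserving self-homeomorphisms of the surface of genus two have points of period at most two}, Proc. Amer. Math. Soc. 124 (1996).
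\bibitem[DFF]{DFF} S. Druck, F. Fang and S. Firmo, \emph{Fixed points of discrete nilpotent group actions on $S^2$}, Ann. Inst. Fourier 52 (2002).
\bibitem[FLM]{FLM} B. Farb, A. Lubotzky and Y. Minsky, \emph{Rank-1 phenomena for mapping class groups}, Duke Math. J. 106 (2001).
\bibitem[FLR]{FLR} S. Firmo, P. Le Calvez and J. Rib\'on, \emph{Fixed points of nilpotent actions on $\R^2$}; results as quoted in \cite[section 3.3]{R2}.
\bibitem[FHP1]{FHP1} J. Franks, M. Handel and K. Parwani, \emph{Fixed points of abelian actions on $S^2$}, Ergodic Theory Dynam. Systems 27 (2007).
\bibitem[FHP2]{FHP2} J. Franks, M. Handel and K. Parwani, \emph{Fixed points of abelian actions}, J. Mod. Dyn. 1 (2007).
\bibitem[Ga]{Ga} J.-M. Gambaudo, \emph{Periodic orbits and fixed points of a $C^1$ orientation-preserving embedding of $D^2$}, Math. Proc. Cambridge Philos. Soc. 108 (1990).
\bibitem[Ha]{Ha} M. Handel, \emph{Commuting homeomorphisms of $S^2$}, Topology 31 (1992).
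\bibitem[Iv]{Iv} N. Ivanov, \emph{Subgroups of Teichm\"uller modular groups}, Transl. Math. Monogr. 115, Amer. Math. Soc., 1992.
\bibitem[Ja]{Ja} O. Jaulent, \emph{Existence d'un feuilletage positivement transverse \`a un hom\'eomorphisme de surface}, Ann. Inst. Fourier 64 (2014).
\bibitem[JG]{JG} B. Jiang and J. Guo, \emph{Fixed points of surface diffeomorphisms}, Pacific J. Math. 160 (1993).
\bibitem[JWZ]{JWZ} B. Jiang, S. Wang and Q. Zhang, \emph{Bounds for fixed points and fixed subgroups on surfaces and graphs}, Algebr. Geom. Topol. 11 (2011).
\bibitem[Ke]{Ke} S. Kerckhoff, \emph{The Nielsen realization problem}, Ann. of Math. 117 (1983).
\bibitem[Li]{Li} E. Lima, \emph{Common singularities of commuting vector fields on 2-manifolds}, Comment. Math. Helv. 39 (1964).
\bibitem[MM]{MM} H. Masur and Y. Minsky, \emph{Geometry of the complex of curves I: Hyperbolicity}, Invent. Math. 138 (1999).
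\bibitem[Ni]{Ni} J. Nielsen, \emph{Fixpunktfrie afbildninger}, Mat. Tidsskr. B (1942).
\bibitem[Pl]{Pl} J. Plante, \emph{Fixed points of Lie group actions on surfaces}, Ergodic Theory Dynam. Systems 6 (1986).
\bibitem[R1]{R1} J. Rib\'on, \emph{Fixed points of nilpotent actions on $\Sp$}, arXiv:1208.4510.
\bibitem[R2]{R2} J. Rib\'on, \emph{Fixed points of nilpotent actions on surfaces of negative Euler characteristic}, arXiv:2101.04871.
\end{thebibliography}

\end{document}
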